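# Stable Van Dommelen–Shen singularities for the viscous two-dimensional Prandtl system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Van Dommelen–Shen singularity occurs, and is stable, for the unsteady Prandtl system with viscosity and no-slip condition. Collot, Ghoul and Masmoudi established this scenario for the inviscid system. We show that every nondegenerate separation of the pressureless inviscid system with Gevrey-2 datum persists for small viscosity, all the way to the singular time. Consequently, at unit viscosity and for any analytic outer flow, a nonempty open set of data separates with the Van Dommelen–Shen profile. No symmetry is assumed. The main step is to show that these solutions stay smooth in Lagrangian variables up to and including the time of separation.

## 1. Introduction

We study the Prandtl system with viscosity $\nu>0$ on $\Omega=\mathbb T\times[0,\infty)$:
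$$
\begin{cases}
u_t+uu_x+vu_y-\nu u_{yy}=-P,\qquad u_x+v_y=0,\\
u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to\infty}u=u^E,\qquad u|_{t=0}=u_0 .
\end{cases}\tag{1.1}
$$
The outer velocity $u^E(t,x)$ and the pressure gradient $P=p^E_x(t,x)$ are given, and satisfy $u^E_t+u^Eu^E_x=-P$.

### 1.1. Historical background

#### 1.1.1. Unsteady separation

Van Dommelen and Shen [16] found numerically that a solution of (1.1) can break down in finite time by ejecting fluid away from the wall. They worked in Lagrangian variables, where their solution appeared to remain smooth. Assuming this smoothness, one formally obtains a self-similar structure of width $(T-t)^{3/2}$ and height $(T-t)^{-1/4}$, see Van Dommelen and Cowley [15]. Eulerian treatments are given in [2, 8].

#### 1.1.2. Well-posedness

Without monotonicity in $y$, the system is locally well-posed for analytic data [11, 14]. Dietert and Gérard-Varet [6] reached the Gevrey class 2, see also Li, Masmoudi and Yang [13]. This index matches the instability found by Gérard-Varet and Dormy [9].

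#### 1.1.3. Rigorous results on singularities

For $\nu=0$, Collot, Ghoul and Masmoudi [4] proved that the Van Dommelen–Shen scenario is generic among singularities away from the wall. In that case each particle's tangential position solves an ODE, so Lagrangian smoothness is automatic.

For $\nu>0$, the blow-up results we know concern solutions that are odd in $x$, for which $u_x|_{x=0}$ solves a closed equation. E and Engquist [7] and Kukavica, Vicol and Wang [12] proved blow-up for that equation. Collot, Ghoul, Ibrahim and Masmoudi [3] described a stable blow-up for it, of height $(T-t)^{-1/2}$, and controlled the two-dimensional solution for $|x|\lesssim(T-t)^{7/4}$. A recent analogue for the inviscid primitive equations is in [5]. These results do not exclude an earlier singularity off the axis. It is pointed out in [3] that the stable two-dimensional singularity should be the non-symmetric one of Van Dommelen and Shen. To our knowledge, no solution of (1.1) with this behaviour had been constructed.

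### 1.2. Results

#### 1.2.1. Lagrangian formulation

Let $x(t,z)$ and $u(t,z)$ be the tangential position and velocity of the particle issued from $z=(X,Y)\in\Omega$. Set
$$
\{f,g\}=f_Xg_Y-f_Yg_X,\qquad D=\{x,\cdot\},\qquad \omega=Du,\qquad q=D\omega .
$$
Incompressibility gives $D=\partial_y$, so that (1.1) becomes, as in [16],
$$
x_t=u,\qquad u_t=\nu D^2u-P(t,x),\qquad u|_{Y=0}=0,\qquad (x,u)|_{t=0}=(X,u_0).\tag{1.2}
$$
We use the commuting conormal fields $Z=(\partial_X,M\varphi\,\partial_Y)$, where $\varphi=1-e^{-Y}$ and $M\ge1$ is a constant.

A solution of (1.2) on $[0,T)$ is called *regular* if it is smooth for $Y>0$, if $x,u,\nabla x,\nabla u$ are continuous up to the wall, and if on every compact time interval
$$
|u|+|\nabla Z^nu|\le C^{n+1}n!^2\ \ (n\geq 0),\qquad
\|\nabla\omega\|_{L^\infty}+\|\nabla q\|_{L^2_Y(0,1;L^\infty_X)}\in L^2_t .\tag{1.3}
$$

#### 1.2.2. The data and the profile

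For $R>0$, let $\mathcal G_R$ be the Banach space of functions on $\Omega$ that vanish at $y=0$ and satisfy
$$
\|u_0\|_{\mathcal G_R}=\sup_{i,j\geq0}\frac{R^{i+j}}{(i+j)!^2}\,\|e^y\partial_x^i\partial_y^{j+1}u_0\|_{L^\infty}<\infty .
$$
Let $\mathcal S$ be the set of $\bar u\in\mathcal G_R$ such that
$$
-1/\bar T:=\inf_{\{\bar u_y=0\}}\bar u_x<\min_x\bar u_x(x,\infty).
$$
The number $\bar T>0$ is the separation time found in [4] for $\nu=0$ and $P=0$.

**Definition 1.1.** A datum $\bar u\in\mathcal S$ is *nondegenerate* if the infimum is attained at a single point $\bar z$, if $\bar u_{yy}(\bar z)\ne0$, and if $\bar u_x$ has positive second derivative at $\bar z$ along the curve $\{\bar u_y=0\}$.

This is the generic condition of [4] for $P=0$. Nondegenerate data are open and dense in $\mathcal S$ (Appendix B). An example is $\bar u=2e(2-\sin x)\,ye^{-2y}$.

To recall the profile, set
$$
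\Phi(a,b)=\Big(a+a^3+b^2,\ \int_{-\infty}^b\frac{d\tilde b}{1+3\tilde a^2}\Big),\qquad\text{where }\ \tilde a+\tilde a^3+\tilde b^2=a+a^3+b^2 .
$$
By [4, Proposition 1], up to a rescaling, $\Phi$ is an analytic area preserving diffeomorphism from $\mathbb R^2$ onto a domain $\mathcal D=\{0<\mathcal Y<2\mathcal Y^*(\mathcal X)\}$, with $\mathcal Y^*(\mathcal X)\approx(1+|\mathcal X|)^{-1/6}$. The Van Dommelen–Shen profile is defined on $\mathcal D$ by $\Theta(\Phi(a,b))=-a$.

#### 1.2.3. Stable separation with viscosity

**Theorem 1.** *Let $R,L>0$, let $\bar u\in\mathcal G_R$ be nondegenerate, and let $T_1>\bar T$. There is $\epsilon_0>0$ with the following property. Assume that:*

- *$0<\nu\le\epsilon_0$;*
- *the outer flow is smooth on $[0,T_1]\times\mathbb T$, and $P,P_t$ extend holomorphically to $|\operatorname{Im}x|<1/L$ with $|P|+|P_t|\le L\nu$;*
- *$\|u_0-\bar u\|_{\mathcal G_R}\le\epsilon_0$ and $u_0(\cdot,\infty)=u^E(0,\cdot)$.*

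*Then there are a time $T=\bar T+O(\nu^{1/2}+\|u_0-\bar u\|_{\mathcal G_R})$, a function $x^*\in C^\infty([0,T])$, and parameters $\lambda_1,\lambda_2>0$, $\iota=\pm1$, such that the following holds with $\tau=T-t$.*

*(i) Lagrangian regularity. System (1.2) has a unique regular solution on $[0,T)$. It defines a classical solution of (1.1), with $u$ and $u_y$ bounded. The pair $(x,u)$ extends smoothly to $[0,T]\times\{Y>0\}$, and $\nabla x(T)$ vanishes at exactly one point $z^*$.*

*(ii) Self-similarity. For every $k$ and every compact set $\mathcal K\subset\mathcal D$, in $C^k(\mathcal K)$ as $t\uparrow T$,*
$$
u\big(t,\ x^*(t)+\iota\lambda_1\tau^{3/2}\mathcal X,\ \lambda_2\tau^{-1/4}\mathcal Y\big)
=\dot x^*(t)+\iota\lambda_1\tau^{1/2}\big(\Theta(\mathcal X,\mathcal Y)+O(\tau^{1/4})\big).
$$

*(iii) Separation and displacement line. Along the trajectory of $z^*$, one has $y\sim\lambda_2\mathcal Y^*(0)\tau^{-1/4}$, $u_x\sim-1/\tau$ and $u_y\to0$. For a fixed large $Y_2$, the material line $\{Y=Y_2\}$ is a graph $y=y^*(t,x)$. Uniformly for $(t,x)$ near $(T,x^*(T))$,*
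$$
y^*(t,x)=\frac{2\lambda_2}{\tau^{1/4}}\,\mathcal Y^*\Big(\iota\frac{x-x^*(t)}{\lambda_1\tau^{3/2}}\Big)+O(1).
$$

*(iv) Reconnection. As $(t,x)\to(T,x^*(T))$, one has $u(t,x,y)\to f_-(y)$ and $u(t,x,y^*(t,x)+y)\to f_+(y)$, locally uniformly in $y$. Moreover $f_\mp(y)-\dot x^*(T)\sim\iota\lambda_1\lambda_2^2y^{-2}$ as $y\to\pm\infty$.*

A scaling removes the smallness of both the viscosity and the pressure.

**Theorem 2.** *Let $\nu=1$, $R>0$, and let the outer flow be real analytic near $t=0$. Among the $u_0\in\mathcal G_R$ with $u_0(\cdot,\infty)=u^E(0,\cdot)$, there is a nonempty open set for which (i)–(iv) hold at some finite time $T$.*

*Proof.* Take a nondegenerate $\bar u$ with $\bar u(\cdot,\infty)=0$. The function $\epsilon u(\epsilon t,x,y)$ solves (1.1) with viscosity $\epsilon$ and pressure gradient $\epsilon^2P(\epsilon t,x)$. For small $\epsilon$, Theorem 1 therefore applies whenever $\|\epsilon u_0-\bar u\|_{\mathcal G_R}<\epsilon_0$. This set contains $\epsilon^{-1}\bar u+(1-e^{-y})u^E(0,x)$. ∎

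We add three comments.

*1.* Statement (i) proves, for these solutions, the regularity hypothesis on which the formal theory [15] rests. The stability holds at the Gevrey index of the sharp local theory.

*2.* Theorem 2 covers the outer flow $u^E=2\sin x$ of a cylinder. It does not cover the impulsive initial datum of [16]. We do not claim that, at fixed viscosity, these solutions are dense among all singular ones.

*3.* The inviscid theorem of [4] allows $C^4$ data and $x\in\mathbb R$, and includes weighted estimates near $\partial\mathcal D$ that we do not pursue. In view of [9], finite regularity is not expected to suffice when $\nu>0$.

### 1.3. Ideas of the proof and organisation of the paper

Two obstacles stand in the way of (i).

The first is the loss of derivatives. We use the system $\omega_t=\nu D^2\omega$, $x_{tt}=\nu D\omega-P$. The dissipation in the first equation controls the force in the second at the cost of one derivative of $x$. One space derivative is thus lost for two time derivatives, which Gevrey-2 regularity tolerates. This is a Lagrangian counterpart of the cancellations in [6, 13]. As there and in [11], the loss is compensated by a shrinking radius.

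The second is that $D$ vanishes at $(T,z^*)$. Commuting $n$ derivatives with $D^2$ gives a growth rate $n^2$, which no Gevrey class tolerates. To remove it, we measure the $n$-th derivative with a radius that depends on $n$ and on the point, roughly
$$
\rho_n=\frac{(T-t+1/n)^{3/2}}{|Zx|+1/n}.
$$
The denominator cancels the leading commutator, because $dx$ is invariant under the flow of $D$. The remaining rate is $\nu n/(T-t+1/n)$, and the numerator absorbs it. Since $\rho_n\gtrsim n^{-3/2}$, the solution is still Gevrey $7/2$ at time $T$.

Once (i) is known, the asymptotics follow from area preservation, as in [4, 15]. The general principle of unfolding a singularity by a degenerate change of variables is that of Alinhac's geometric blow-up [1].

Section 2 sets up the geometry and an approximation scheme. Section 3 contains the commutator estimate. Statement (i) is proved in Section 4, and (ii)–(iv) in Section 5. The appendices treat uniqueness and density.

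**Notation.** We rescale time and velocity so that $\bar T=1$. We write $\nabla=(\partial_X,\partial_Y)$, and $\|\cdot\|$ for the $L^2(\Omega)$ norm. The symmetric tensor $Z^nf$ of conormal derivatives of order $n$ carries the Euclidean norm, and $\operatorname{Sym}$ denotes symmetrisation. In Sections 2, 3 and 4.1, implicit constants depend only on $\bar u,R,L,T_1$.

## 2. Characteristics and approximate solutions

### 2.1. Geometry of the tangential displacement

**Lemma 2.1.** *Let $x\in C^1(\Omega)$ be smooth for $Y>0$, with $x-X$ periodic, bounded, and zero on the wall. Assume that $\nabla x$ is bounded and nowhere zero, and that $x_X\ge c>0$ for large $Y$. Then every level set of $x$ is a single orbit of $D$, going from the wall to $Y=\infty$. If $y(z)$ is the time this orbit takes to reach $z$, then $z\mapsto(x,y)$ is an area preserving bijection of $\Omega$, in which $D=\partial_y$.*

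*Proof.* Lift to $X\in\mathbb R$. The level sets are closed one-dimensional submanifolds, bounded in $X$. No component is a circle, since a circle would enclose a critical point. As $DY=x_X>0$ on the wall and for large $Y$, each component starts on the wall and ends at infinity. There is only one component, since $x=X$ on the wall. It takes infinite time to reach infinity because $D$ is bounded. Finally $\{x,y\}=Dy=1$. ∎

Set $\bar x=X+t\bar u$. We work under the assumption
$$
\mathcal E(t):=\sum_{n\le3}\|Z^n(x-\bar x)\|_{L^\infty}+\|Z^n(u-\bar u)\|_{L^\infty}\le\epsilon_1,\qquad t\le1+\epsilon_1\leq T_1.\tag{2.1}
$$

**Lemma 2.2.** *There are $M,Y_1,Y_2,c_*,\epsilon_1>0$ and a rectangle $\mathcal N=I\times I'\subset\{2Y_1<Y<Y_2\}$ centred at $\bar z$ such that (2.1) implies the following.*

*(a) One has $x_X\ge1/2$ for $Y\le2Y_1$, and $x_X\ge c_*$ for $Y\ge Y_2$. Moreover $|Zx|\ge c_*$ unless $t\ge1/2$ and $z\in\mathcal N$.*

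*(b) For $t\ge1/2$, one has $x_{YY}\ne0$ in $\mathcal N$, and $\{x_Y=0\}\cap\mathcal N$ is a graph $Y=\gamma(t,X)$ over $I$. The function $S(t,X)=x(t,X,\gamma(t,X))$ satisfies $S_{XXX}>0$. The minimum $\Sigma(t)=\min_IS_X$ is attained inside $I$, and $\Sigma(t)=1-t+O(\mathcal E(t))$.*

*(c) For $t\ge1/2$, in $\mathcal N$, one has $|Zx|\ge0.99\,\Sigma$, $\ |Zu|\le1.05$ and $\partial_X[u(t,X,\gamma)]\le-0.99$.*

*Proof.* For $t\le1$, the equation $\nabla\bar x=0$ means $\bar u_Y=0$ and $\bar u_X=-1/t$. It holds only at $(1,\bar z)$. Also $\bar x_X=1$ on the wall, and $\bar x_X$ is bounded below by a positive constant for large $Y$. By compactness, (a) holds for any $\mathcal N$ once $c_*$ and $\epsilon_1$ are small.

If $\mathcal N$ is small and $I$ is short compared with $I'$, then (b) holds for $\bar x$ by Definition 1.1. It persists by the implicit function theorem.

In $\mathcal N$ we have $|x_{XY}|\le C'\inf_{\mathcal N}|x_{YY}|$, with $C'$ depending only on $\bar u$. Hence $|\gamma_X|\le C'$, and
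$$
\Sigma\le x_X(t,X,\gamma)\le|x_X|+C'|x_Y|\le\big(1+C'^2(M\varphi)^{-2}\big)^{1/2}|Zx| .
$$
We fix $M$ large to get the first bound in (c). As $\nabla\bar u(\bar z)=(-1,0)$, the other two follow on shrinking $\mathcal N$, and then $\epsilon_1$. ∎

### 2.2. The splitting scheme

Let $\Delta>0$ be small and $t_i=i\Delta$. Put $(\alpha,\beta)=(0,2)$ on the first half of each interval $[t_i,t_{i+1})$, and $(\alpha,\beta)=(2,0)$ on the second half. We solve the Lie–Trotter approximation
$$
x_t=\alpha u,\qquad u_t=\beta\big(\nu D^2u-P(t,x)\big),\qquad u|_{Y=0}=0,\qquad(x,u)|_{t=0}=(X,u_0).\tag{2.2}
$$
The steps with $\beta=0$ are explicit. When $\alpha=0$, the function $x$ is frozen, and in the coordinates of Lemma 2.1 we solve a Dirichlet heat equation on a half-line. The scheme can thus be continued as long as that lemma applies.

The following qualitative facts justify our computations at fixed $\Delta$. At the end of each half step, $x-X$ and $u$ are smooth up to the wall with bounded derivatives, and $x_Y,u_Y$ decay rapidly with all their derivatives. This follows by induction from the heat kernel formula, since $y\approx Y$ and the change of variables has derivatives of polynomial growth. The same formula shows that $Z^nq$ is bounded, that $Z^n\omega,Z^nq\in C_tL^2$, and that $\nabla Z^nq\in L^2_tL^2$. No compatibility condition on $q$ is needed, because $\partial_x$ and $y\partial_y+2(t-t_i)\partial_t$ preserve solutions of the Dirichlet heat equation.

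Since $\{u,u\}=0$ and $D(P(t,x))=0$, we have the exact identities
$$
\omega_t=\beta\nu Dq,\qquad q_t=\beta\nu D^2q+\alpha\{u,\omega\}.\tag{2.3}
$$
When $\beta\ne0$, we have $q=\ell$ on the wall, where $\ell=\nu^{-1}P(t,X)e^{-Y}$.

Let $(x^0,u^0)$ solve $x^0_t=\alpha u^0$, $u^0_t=-\beta P(t,x^0)$ with data $(X,u_0)$. Then $\{x^0,u^0\}=\omega_0:=\partial_Yu_0$ at all times. The flow of this ODE is holomorphic in a fixed complex neighbourhood of the real data. Composition with $u_0$ therefore gives
$$
|\nabla Z^nx^0|+|\nabla Z^nu^0|\le C^{n+1}n!^2,\qquad|Z^n(\partial_x^jP(t,x^0))|\le\nu C^{n+j+1}j!\,n!^2 .\tag{2.4}
$$
The functions $\omega_0,\partial_Y\omega_0,\ell,\ell_t$ and their gradients obey Gevrey-2 bounds of the same kind, with a factor $e^{-Y}$.

The differences $\xi=x-x^0$ and $\zeta=u-u^0$ vanish at $t=0$ and satisfy
$$
\xi_t=\alpha\zeta,\qquad\zeta_t=\beta\big(\nu q-P(t,x)+P(t,x^0)\big),\qquad D\zeta=\omega-\omega_0-\{\xi,u^0\}.\tag{2.5}
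$$

**Standing assumption for Sections 3 and 4.1.** *The solution of (2.2) exists and satisfies (2.1) on $[0,\hat t]$. If $\hat t\ge1/2$, then $\Sigma(\hat t)\ge\Delta$.*

Let $t^\flat=\int_0^t\alpha\in[t-\Delta/2,t]$. Put $T'=\hat t^{\,\flat}+\Sigma(\hat t)$ if $\hat t\ge1/2$, and $T'=1$ otherwise. Then $T'>\hat t$.

Since $S_t=\alpha u(t,X,\gamma)$, Lemma 2.2(c) gives $\Sigma(t)\ge0.99(T'-t^\flat)$ on $[1/2,\hat t]$. Hence, at every point,
$$
\text{either}\quad|Zx|\ge c_*,\qquad\text{or}\quad T'-t^\flat\le1.05|Zx|\ \text{ and }\ |Zu|\le1.05 .\tag{2.6}
$$

## 3. Gevrey norms adapted to the characteristics

### 3.1. The weights

For a function $B\ge0$ on $\Omega$, set
$$
N(B)=\|B\|_{L^\infty(Y\ge Y_1)}+\|B\|_{L^2_Y(0,Y_1;L^\infty_X)} .
$$
With a large constant $K_0$, define
$$
\Lambda_0=1+\|\nabla\omega\|_{L^\infty}^2+N(|\nabla(q-\ell)|),\qquad
\theta=K_0t+\min\Big(1,\nu^{5/4}\!\int_0^t\beta\Lambda_0^2\Big),\qquad K=\theta'.
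$$
Thus $K\ge K_0$ and $\int K\,dt\lesssim1$. For $n\ge1$ and a small $\delta>0$, let
$$
\tau_n=T'-t+\tfrac1n,\qquad\sigma_n=T'-t^\flat+\tfrac1n,\qquad G_n=(|Zx|^2+n^{-2})^{1/2},
$$
$$
\rho_n=e^{-\theta}\frac{\sigma_n^{4/3}\tau_n^{1/6}}{G_n},\qquad W_n=\frac{(\delta\rho_n)^n}{n!^2},\qquad\kappa_n=\frac{n^2}{\rho_n},\qquad\mu_n=\frac n{\tau_n}.
$$
Here $\kappa_n$ is the cost of one derivative, and $\mu_n$ is the damping produced by the decay of the radius.

A *multiplier* is a sequence $m_n=\kappa_n^sn^i\mu_n^j$ with $m_n\gtrsim\kappa_n$. Only finitely many will be used. We put $W_0=1$. In all the other sequences, and in powers of $n$, the index $0$ is read as $1$. Define, pointwise in $(t,z)$,
$$
[f]=(m_nW_nZ^nf)_{n\ge0},\qquad|f|_m=|[f]|_{\ell^2},\qquad\langle f\rangle_m=|(m_nW_n\nabla Z^nf)_{n\geq0}|_{\ell^2},
$$
and let $\|f\|_m=\|\,|f|_m\|$. A numerical subscript $s$ stands for $m=\kappa^s$. Until the end of Section 3.2, implicit constants do not depend on $\delta$.

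**Lemma 3.1.** *For $K_0$ large,*
$$
\tau_n^{3/2}\lesssim\rho_n\lesssim G_n^{1/2}\lesssim1,\qquad n+G_n^{-2}\lesssim\mu_n\le n^2\lesssim\kappa_n\lesssim n^{1/2}\mu_n^{3/2},\tag{3.1}
$$
$$
m_{n+1}W_{n+1}\approx\delta\kappa_n^{-1}m_nW_n,\qquad\kappa_l\lesssim\kappa_n\ \text{ for } l\le n,\tag{3.2}
$$
$$
-\partial_t\log(m_nW_n)\ge c(nK+\mu_n)-CK.\tag{3.3}
$$
*If $n=j+k+l$ with $k\le l$, then*
$$
\frac{n!}{j!\,k!\,l!}M^jm_nW_n\lesssim\varpi\,(C\delta)^j2^{-k}(\kappa_kW_k)(m_lW_l),\tag{3.4}
$$
*where $\varpi=1$ if $j+k=0$, $\ \varpi=1/n$ if $j+k=1$, and $\varpi=1/\kappa_n$ if $j+k\ge2$.*

*Proof.* By (2.6), $\tau_n\le\sigma_n\lesssim G_n\lesssim1$. Together with $G_n\ge1/n$, this gives (3.1).

For $r,\epsilon>0$ one has $\max(r,\epsilon)(r+\epsilon)\le1.208(r^2+\epsilon^2)$. Note that $1.05^2\cdot1.208<4/3$. Treat $\epsilon=1/n$ as a continuous variable. In the second case of (2.6) we obtain
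$$
|\partial_t\log G_n|\le\frac{\alpha|Zu||Zx|}{G_n^2}\le\frac{4\alpha}{3\sigma_n},\qquad\partial_\epsilon\log G_n\le\frac4{3\sigma_n}.
$$
In the first case, both derivatives are $O(1)$. Therefore
$$
-\partial_t\log\rho_n\ge\frac K2+\frac1{6\tau_n},\qquad\rho_n\le e^{C/k}\rho_k\quad(n\ge k\geq1).
$$
The first inequality gives (3.3) for large $n$. For bounded $n$, all the terms in (3.3) are $O(K)$.

For $l\le n$, each of $\tau_l/\tau_n$, $\sigma_l/\sigma_n$, $G_l/G_n$ lies in $[1,n/l]$. This and the second inequality give (3.2), and also $m_l\approx m_n$ for $n/2\le l\le n$.

For (3.4), first let $j=0$ and $k\ge1$. Then
$$
\binom nk\frac{W_n}{W_kW_l}=\binom nk^{-1}\Big(\frac{\rho_n}{\rho_k}\Big)^k\Big(\frac{\rho_n}{\rho_l}\Big)^l
\lesssim\Big(\frac kn\Big)^k\frac{\rho_n}{\rho_k}=\Big(\frac kn\Big)^{k-2}\frac{\kappa_k}{\kappa_n},
$$
which suffices since $k\le n/2$. For $j\ge1$, (3.2) gives
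$$
\binom njM^jm_nW_n\le(C\delta)^jm_{n-j}W_{n-j}\prod_{n-j<i\le n}\frac i{\kappa_i}.
$$
The product equals $n/\kappa_n$ if $j=1$, and is at most $C^j/\kappa_n$ if $j\ge2$. We conclude by the case $j=0$. ∎

We record some consequences. By (3.3), the weights are nonincreasing in time up to a constant factor. Also, for any $V(t)$,
$$
\frac d{dt}|m_nW_nV|^2+c(nK+\mu_n)|m_nW_nV|^2\lesssim K|m_nW_nV|^2+\mu_n^{-1}|m_nW_nV_t|^2 .\tag{3.5}
$$
With $J=1/(M\varphi)$, one has $\{g,f\}=J(Z_1gZ_2f-Z_2gZ_1f)$. Hence
$$
Z^n\{g,f\}=\sum_{j+k+l=n}\frac{n!}{j!\,k!\,l!}\operatorname{Sym}\big(c_j\otimes\{Z^kg,Z^lf\}\big),\qquad c_j=\frac{Z^jJ}J,\tag{3.6}
$$
where brackets are taken componentwise. Here $c_0=1$, and for $j\ge1$ the only nonzero entry of $c_j$ is $(-M)^je^{-Y}$. By (3.4) and Young's inequality, for small $\delta$,
$$
|fg|_m\lesssim|f|_1|g|_m+|f|_m|g|_1,\qquad|\{f,g\}|_m\lesssim\langle f\rangle_1\langle g\rangle_m+\langle f\rangle_m\langle g\rangle_1 .\tag{3.7}
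$$

### 3.2. The commutator estimate

**Lemma 3.2.** *Let $\delta$ be small, and assume $\langle\xi\rangle_5\le\delta^2$. For each multiplier $m$,*
$$
[Df]=(1+\mathcal C)D[f]+\mathcal A[f]+\mathcal Rf.\tag{3.8}
$$
*Here $\mathcal C(t,z)$ and $\mathcal A(t,z)$ are block lower triangular in $n$, and*
$$
\|\mathcal C\|_{\ell^2\to\ell^2}\le\tfrac1{10},\qquad|\mathcal AF|+|\mathcal A^*F|+|(D\mathcal C)^*F|\le C_\delta|\mu^{1/2}F| .
$$
*The remainder $\mathcal R$ is zero if $m\lesssim\kappa^4$, and in all cases*
$$
|\mathcal Rf|\lesssim\langle\xi\rangle_m|\nabla f|+\langle\xi\rangle_{m/n}\langle f\rangle_1 .\tag{3.9}
$$

*Proof.* **Step 1.** *Preliminary bounds.* The hypothesis and (2.4) give
$$
|\nabla Z^kx|\lesssim1\quad(k\le2),\qquad\sum_{k\ge1}|\kappa_k^5W_k\nabla Z^kx|^2\lesssim\delta^2 .\tag{3.10}
$$
For $x^0$, the second bound holds with any multiplier in place of $\kappa^5$.

Let $\chi(Y)$ be a cutoff equal to $1$ on $[0,Y_1]$ and to $0$ beyond $2Y_1$. Then $\partial_Y=\psi D+\psi'\cdot Z$, with $\psi=\chi/x_X$ and $\psi'=(\chi x_Y/x_X,(1-\chi)J)$. The functions $\psi,D\psi,\psi'$ are bounded. Thus
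$$
|\nabla f|\lesssim|Df|+|Zf|,\qquad\{g,f\}=\psi g_X\,Df+O(|\nabla g|)\cdot Zf.\tag{3.11}
$$
Write $p=Zx$, so that $D=Jp^\perp\cdot Z$. We have $|Dp|\lesssim|p|$, because $J$ is bounded for $Y\ge Y_1$ and $|p|\ge1/2$ for $Y\le Y_1$. Hence $|D\log G_n|\lesssim1$, and
$$
m_lW_l\,DZ^lf=D[f]_l+O(l)[f]_l .\tag{3.12}
$$
We now apply (3.6) with $g=x$. The term $j=k=0$ is $DZ^nf$.

**Step 2.** *The terms with $j+k=1$.* Their sum is
$$
n\operatorname{Sym}\big(c_1\otimes DZ^{n-1}f+\{p,Z^{n-1}f\}\big).
$$
Write $G=G_n$. The two-dimensional identity $\{g,f\}\,p=Df\,Zg-Dg\,Zf$ gives
$$
G^2\{g,f\}=(p\cdot Zg)Df-(p\cdot Zf)Dg+n^{-2}\{g,f\}.
$$
We use it with $g$ a component of $p$, and expand the last bracket by (3.11). With $i_p$ the contraction with $p$, the sum becomes
$$
-\frac n{G^2}\operatorname{Sym}(Dp\otimes i_pZ^nf)+n\operatorname{Sym}(w\otimes DZ^{n-1}f)+O(1/G)\,Z^nf.\tag{3.13}
$$
Here $w=c_1+G^{-2}\big((p\cdot Z)p+n^{-2}\psi p_X\big)$ satisfies $|w|+|Dw|\lesssim1/G$.

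Consider the first term of (3.13). Let $\hat p=p/|p|$ and write $Dp=d_1\hat p+d_2\hat p^\perp$. The tensors
$$
e^n_i=\binom ni^{1/2}\operatorname{Sym}\big(\hat p^{\otimes(n-i)}\otimes(\hat p^\perp)^{\otimes i}\big),\qquad0\le i\le n,
$$
form an orthonormal basis of the symmetric $n$-tensors. One has $i_{\hat p}e_i^n=\sqrt{1-i/n}\,e_i^{n-1}$ and $i_{\hat p^\perp}e^n_i=\sqrt{i/n}\,e^{n-1}_{i-1}$. Symmetrised multiplication by a vector is the adjoint of contraction with it. The first term of (3.13) therefore equals $-n(D\log G)Z^nf+QZ^nf$, where
$$
Qe_i^n=\frac{|p|}{G^2}\Big(i\,d_1e_i^n-\sqrt{(n-i)(i+1)}\,d_2e^n_{i+1}\Big).
$$

The action of $Q$ on $e^n_0$ has norm $O(\sqrt n)$. On the span of the other basis vectors, $Q=|p|G^{-2}(d_1H_1-d_2H_2)\,i_{\hat p^\perp}$, where
$$
H_1e^{n-1}_{i-1}=\sqrt{ni}\;e_i^n,\qquad H_2e^{n-1}_{i-1}=\sqrt{n(n-i)(i+1)/i}\;e^n_{i+1}.
$$
These two operators have norm $O(n)$. Their $D$-derivatives have norm $O(n^2)$, since $|D\hat p|\lesssim1$ and the generator of rotations has norm at most $n$ on $n$-tensors.

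Now $|p|\,i_{\hat p^\perp}Z^nf=J^{-1}DZ^{n-1}f$. Moreover $J^{-1}Dp=(p^\perp\cdot Z)p$ is $O(|p|)$, and so is its $D$-derivative. Altogether, (3.13) equals
$$
-n(D\log G)Z^nf+O\big(\sqrt n+1/G\big)Z^nf+\Gamma\,DZ^{n-1}f,\qquad|\Gamma|\lesssim\frac nG,\quad|D\Gamma|\lesssim\frac{n^2}G .
$$

The weight cancels the first of these terms. Indeed $D\log(m_nW_n)=-(n-s)D\log G$, so that
$$
m_nW_n\big(DZ^nf-n(D\log G)Z^nf\big)=D[f]_n+O(1)[f]_n .
$$
The second term contributes $O(\mu_n^{1/2})$ to $\mathcal A_{nn}$, by (3.1). For the third we use (3.2) and (3.12), and get
$$
|\mathcal C_{n,n-1}|\lesssim\frac{\delta n}{G\kappa_n}\lesssim\frac\delta{nG^{1/2}}\le\frac\delta{\sqrt n}.
$$
Its contributions to $\mathcal A_{n,n-1}$ and $D\mathcal C_{n,n-1}$ are at most $Cn$ times this bound, hence $O(\mu_n^{1/2})$.

**Step 3.** *The terms with $j+k\ge2$.* Unless $m\lesssim\kappa^4$, we split $x=x^0+\xi$ in the terms with $k>l$, and let $\mathcal Rf$ collect the parts containing $\xi$. Then (3.9) follows from (3.4) with $k$ and $l$ exchanged. Its two terms come from $l=0$ and from $l\ge1$.

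To all the other terms we apply (3.11) and (3.12). For $l\le n-2$, put
$$
B_{nl}=\sum_{j+k=n-l}\frac{n!}{j!\,k!\,l!}M^j\frac{m_nW_n}{m_lW_l}\,\kappa_n|\nabla Z^kx|,
$$
with $x^0$ in place of $x$ where we have split. Define $B'_{nl}$ likewise, with $|\nabla Z^{k+1}x|$ in place of $\kappa_n|\nabla Z^kx|$. Up to constants, these terms contribute at most:

- $B_{nl}$ to $\mathcal C_{nl}$ and to $\mathcal A_{nl}$;
- $\delta^{-1}B_{nl}$ to $\mathcal A_{n,l+1}$;
- $B_{nl}+B'_{nl}$ to $D\mathcal C_{nl}$.

By (3.4), the part $k\le l$ of $B$ is dominated by a convolution kernel of mass
$$
\sum_{j+k\ge2}(C\delta)^j2^{-k}\kappa_kW_k|\nabla Z^kx|\lesssim\delta .
$$
For $k>l$, we use (3.4) for the multiplier $\kappa m$, with $k$ and $l$ exchanged. As $m_l\gtrsim\kappa_l$, the summand is at most a constant times $(C\delta)^j2^{-l}\kappa_km_kW_k|\nabla Z^kx|$. By (3.10), this part has Hilbert–Schmidt norm $O(\delta)$.

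Thus $B$ has operator norm $O(\delta)$. The same argument and (3.2) show that $B'$ is bounded. Taking $\delta$ small ends the proof. ∎

### 3.3. Embeddings and the energy inequality

We now fix $\delta$, let constants depend on it, and keep the hypothesis $\langle\xi\rangle_5\le\delta^2$.

**Lemma 3.3.** *For $s_1+s_2=2s+2$,*
$$
\langle f\rangle_m\lesssim|Df|_m+|f|_{\kappa m}+\langle\xi\rangle_m\langle f\rangle_1,\tag{3.14}
$$
$$
\sup_\Omega|f|_s^2\lesssim\|f\|^2_{s+2}+\|f\|_{s_1}\|\langle f\rangle_{s_2}\|,\qquad\|\langle f\rangle_1\|_{L^2_YL^\infty_X}\lesssim\|\langle f\rangle_2\|,\tag{3.15}
$$
$$
\|BF\|^2\lesssim N(B)^2\big(\|F\|^2+\|F\|\|DF\|\big).\tag{3.16}
$$
*The last term of (3.14) is absent if $m\lesssim\kappa^4$.*

*Proof.* By (3.2), (3.11) and (3.12), $\langle f\rangle_m\lesssim|D[f]|+|f|_{\kappa m}$. Inverting $1+\mathcal C$ in (3.8) gives (3.14).

We have $|\nabla\log(m_nW_n)|\lesssim n/G_n\lesssim\kappa_n$. The Sobolev inequality on $\mathbb T$ thus gives $\sup_X|f|_s^2\lesssim\int|f|_{s+1}^2dX$, and likewise for $\langle f\rangle_s$. By Cauchy–Schwarz in $n$,
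$$
\big|\partial_Y|f|^2_{s+1}\big|\lesssim|f|_{s+2}^2+|f|_{s_1}\langle f\rangle_{s_2}.
$$
Integrating proves (3.15).

For (3.16), only $Y\le Y_1$ needs an argument. Let $\vartheta(Y)=\int_0^{\min(Y,Y_1)}\sup_XB^2$. Then $D\vartheta=x_X\vartheta'\ge\vartheta'/2$, and $\vartheta$ vanishes on the wall. As $D$ is divergence free,
$$
\int D\vartheta\,|F|^2=-2\int\vartheta\,F\cdot DF\le2N(B)^2\|F\|\|DF\|.\qquad∎
$$

**Lemma 3.4.** *Let $f_t=\beta\nu Dh+g$ and $h=Df+r$. Assume that $f$ or $h$ vanishes on the wall when $\beta\ne0$. For small $\nu$,*
$$
\frac d{dt}\|f\|_m^2+c\beta\nu\big(\|D[f]\|^2+\|h\|_m^2\big)\lesssim K\|f\|_m^2+\|g\|_m^2+\beta\nu\Big(\|r\|_m^2+\|\mathcal Rf\|^2+\int|f|_m|\mathcal Rh|\Big).
$$

*Proof.* Apply (3.8) to $h$ and integrate by parts. There is no boundary term, since $Z$ is tangent to the wall. We get
$$
\int[f]\cdot[Dh]=-\int D[f]\cdot(1+\mathcal C)[h]+\int[f]\cdot(\mathcal A-D\mathcal C)[h]+\int[f]\cdot\mathcal Rh .
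$$
Insert $[h]=(1+\mathcal C)D[f]+\mathcal A[f]+\mathcal Rf+[r]$. Since $\|\mathcal C\|\le1/10$, the first two integrals add up to at most
$$
-\tfrac12\|D[f]\|^2+C\big(\|\mu^{1/2}[f]\|^2+\|\mathcal Rf\|^2+\|r\|_m^2\big).
$$
The same formula for $[h]$ bounds $\|h\|_m^2$ by these four quantities. By (3.3), the time derivative of the weights produces $-c\|\mu^{1/2}[f]\|^2$. For small $\nu$, this absorbs $C\beta\nu\|\mu^{1/2}[f]\|^2$. ∎

**Remark 3.5.** Identity (3.8) and the Leibniz formulas are triangular in $n$. So (3.7) and Lemma 3.4 hold with all sums truncated at $n\le n_0$, uniformly in $n_0$. The same is true of (3.14), except for the term $|f|_{\kappa m}$. Every use of Gronwall's lemma below is made on truncated sums, after which $n_0\to\infty$. No a priori convergence of the series is assumed.

## 4. Lagrangian regularity up to the singular time

### 4.1. Uniform bounds

**Proposition 4.1.** *Under the standing assumption, for $\epsilon_0$ small, one has on $[0,\hat t]$*
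$$
|\xi|_6+|\zeta|_6\lesssim\nu^{1/2},\qquad\langle\xi\rangle_5+\langle\zeta\rangle_5\lesssim\nu^{1/12},\qquad\|\omega\|_{10}+\|q\|_4+\nu\int_0^{\hat t}\beta\Lambda_0^2\lesssim1,
$$
*uniformly in $\Delta$ and $\hat t$.*

*Proof.* We show by induction on $i$ that, on $[0,t_i]\cap[0,\hat t]$,
$$
|\zeta|_6+\langle\zeta\rangle_5\le\eta,\qquad\|\omega\|_{10}^2+\nu\int_0^t\beta\|q\|_{10}^2\le C_* .\tag{4.1}
$$
The constants $\eta$ (small) and $C_*$ (large) are chosen before $\nu$. The bounds hold at $t=0$. Assume them up to $t_i<\hat t$, and work on $[0,t']$ with $t'=\min(t_i+\Delta/2,\hat t)$. Note that $\alpha=0$ on $(t_i,t')$. We write $\lesssim_*$ when the constant may depend on $C_*$.

**Step 1.** *The displacement.* From $\xi_t=\alpha\zeta$ we get $|\xi|_6+\langle\xi\rangle_5\lesssim\eta$ on $[0,t']$. For small $\eta$, Section 3 therefore applies. Expanding $P$ in Taylor series at $x^0$, and using (2.4) and (3.7), we also get
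$$
|P(t,x)-P(t,x^0)|_m\lesssim\nu|\xi|_m .\tag{4.2}
$$

Let $e=|\zeta|^2_{\kappa^{10}\mu^{1/2}}+|\xi|_{10}^2$. By (2.5), (3.5) and (4.2), pointwise in $z$,
$$
e_t+c|\zeta|^2_{\kappa^{10}\mu}\lesssim Ke+\beta\nu^2|q|_{10}^2 .
$$
Hence $\int_0^{t_i}\|\zeta\|^2_{\kappa^{10}\mu}\lesssim_*\nu$.

Next, put $m'=\kappa^{10}n^{-1/2}$ and $m''=m'\mu^{-1/2}$. By (3.5),
$$
\partial_t\langle\xi\rangle_{m'}^2+cK\langle\xi\rangle_{10}^2\lesssim K\langle\xi\rangle^2_{m'}+\alpha\langle\zeta\rangle^2_{m''} .
$$
The last inequality in (3.1) says that $\kappa m''\lesssim\kappa^{10}\mu$. This is where the lost derivative is recovered. On $[0,t_i]$, (2.5), (3.7) and (3.14) now give
$$
\langle\zeta\rangle_{m''}\lesssim|\omega-\omega_0|_{10}+\langle\xi\rangle_{m'}+|\zeta|_{\kappa^{10}\mu}.
$$
Set $E_0=\|\langle\xi\rangle_{10}\|$ and $E_1=\|\langle\xi\rangle_{\kappa^{10}/n}\|$. Gronwall's lemma and integration in $z$ yield
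$$
\sup_{[0,t']}E_1^2+\int_0^{t'}KE_0^2\lesssim_*1 .\tag{4.3}
$$

**Step 2.** *A low norm of $q$.* Apply Lemma 3.4 to (2.3) with
$$
m=\kappa^4,\quad f=q-\ell,\quad h=Dq,\quad r=D\ell,\quad g=\alpha\{u,\omega\}-\ell_t .
$$
Here $\mathcal R=0$ and $\|r\|_4\lesssim1$. When $\alpha\ne0$, (4.1) is available, and (3.7) and (3.14) give $|\{u,\omega\}|_4\lesssim\langle\omega\rangle_4\lesssim|q|_4+|\omega|_5$. Therefore
$$
\sup_{[0,t']}\|q\|_4^2+\nu\int_0^{t'}\beta\|Dq\|_4^2\lesssim_*1,\qquad\sup_{[0,t']}\|\omega-\omega_0\|_4\lesssim_*\nu^{1/2}.\tag{4.4}
$$
The second bound follows from the first and $\omega_t=\beta\nu Dq$.

Let $\Lambda=1+\sup_\Omega\langle\omega\rangle_1^2+N(\langle q-\ell\rangle_1)$, so that $\Lambda_0\lesssim\Lambda$. By (3.14) and (4.4),
$$
\|\langle\omega\rangle_3\|\lesssim_*1,\qquad\|\langle q\rangle_3\|\lesssim_*1+\|Dq\|_4 .
$$
Then (3.15) gives $\sup|\omega|_2\lesssim_*1$ and $\sup|q|_2^2\lesssim_*1+\|Dq\|_4$. Moreover $\langle\omega\rangle_1\lesssim|q|_1+|\omega|_2$ everywhere, and $\langle q\rangle_1\lesssim|q|_2$ for $Y\ge Y_1$. With the second part of (3.15), we obtain
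$$
\Lambda\lesssim_*1+\|Dq\|_4,\qquad\nu\int_0^{t'}\beta\Lambda^2\lesssim_*1 .\tag{4.5}
$$
For small $\nu$, the minimum defining $\theta$ is therefore given by its second argument. Thus $K=K_0+\nu^{5/4}\beta\Lambda_0^2$ on $[0,t']$.

**Step 3.** *The high norm of $\omega$.* Apply Lemma 3.4 with
$$
m=\kappa^{10},\quad f=\omega,\quad h=q-\ell,\quad r=-\ell,\quad g=\beta\nu D\ell .
$$
By (3.7), $\|g\|_{10}\lesssim\nu(1+E_0)$. By (3.9) and (3.16),
$$
\|\mathcal R\omega\|^2\lesssim\Lambda_0E_0^2+\Lambda E_1^2,
$$
$$
\int|\omega|_{10}|\mathcal Rh|\lesssim(\Lambda_0E_0+\Lambda E_1)\big(\|\omega\|_{10}^2+\|\omega\|_{10}\|D[\omega]\|\big)^{1/2}.
$$
After multiplication by $\nu$, the last expression is bounded by a constant times
$$
\nu^{3/2}(\Lambda_0^2E_0^2+\Lambda^2E_1^2)+\nu^{1/2}\big(\|\omega\|_{10}^2+\|\omega\|_{10}\|D[\omega]\|\big).
$$
We absorb $\|D[\omega]\|$ in the dissipation, and use $\nu\Lambda\le\nu^{1/2}+\nu^{3/2}\Lambda^2$ and its analogue for $\Lambda_0$. This gives
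$$
\frac d{dt}\|\omega\|_{10}^2+c\beta\nu\|q\|_{10}^2\lesssim K\|\omega\|_{10}^2+\nu+\nu^{1/4}KE_0^2+(\nu^{1/2}+\nu^{3/2}\beta\Lambda^2)E_1^2,
$$
with a constant independent of $C_*$. By (4.3) and (4.5),
$$
\sup_{[0,t']}\|\omega\|_{10}^2+\nu\int_0^{t'}\beta\|q\|_{10}^2\le C_1+C(C_*)\nu^{1/4},\tag{4.6}
$$
where $C_1$ does not depend on $C_*$.

**Step 4.** *Smallness of the velocity perturbation.* By (3.14) and (3.15),
$$
\sup|q|_6^2\lesssim\|q\|_8^2+\|q\|_{10}\|\langle q\rangle_4\|\lesssim\|q\|_{10}^2+\|Dq\|_4^2 .
$$
Hence $\nu\int_0^{t'}\beta\sup|q|_6\lesssim_*\nu^{1/2}$. From (2.5) and (4.2) we deduce $|\xi|_6+|\zeta|_6\lesssim_*\nu^{1/2}$.

Hölder's inequality, (4.4) and (4.6) give
$$
\|\omega-\omega_0\|_8\le\|\omega-\omega_0\|_4^{1/3}\|\omega-\omega_0\|_{10}^{2/3}\lesssim_*\nu^{1/6}.
$$
Also $\|\langle\omega-\omega_0\rangle_4\|\lesssim_*1$ by (3.14). So (3.15) yields $\sup|\omega-\omega_0|_5\lesssim_*\nu^{1/12}$.

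Apply (3.14) to $\zeta$, using the last identity in (2.5). With $m=\kappa$ it gives $\langle\zeta\rangle_1\lesssim_*1$. With $m=\kappa^5$ it then gives $\langle\zeta\rangle_5\lesssim_*\nu^{1/12}+\langle\xi\rangle_5$. Since $\langle\xi\rangle_5\lesssim\int_0^t\alpha\langle\zeta\rangle_5$, Gronwall's lemma gives $\langle\xi\rangle_5+\langle\zeta\rangle_5\lesssim_*\nu^{1/12}$.

**Step 5.** *Conclusion.* On $[t',t_{i+1}]\cap[0,\hat t]$, the functions $\zeta$ and $\omega$ do not depend on time. Their norms thus grow by at most a fixed factor. All the estimates above were integrated from time $0$, so their constants do not depend on $i$. We choose $C_*$ to be a large multiple of $1+C_1$, and then $\nu$ small. This gives (4.1) up to $t_{i+1}$.

Hence (4.1) holds on $[0,\hat t]$. Steps 2 and 4 then apply on that whole interval and give the proposition. ∎

### 4.2. Proof of Theorem 1(i)

**Step 1.** *Lifespan of the approximations.* Let $t_\Delta$ be the largest $\hat t$ for which the standing assumption holds. By Proposition 4.1 and the definition of $(x^0,u^0)$,
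$$
\mathcal E(t)\lesssim\nu^{1/2}+\|u_0-\bar u\|_{\mathcal G_R}+\Delta\ll\epsilon_1\qquad\text{on }[0,t_\Delta].
$$
Since $\Sigma=1-t+O(\mathcal E)$, neither inequality in (2.1) is saturated. The scheme can be continued while $\Sigma>0$. Hence $\Sigma(t_\Delta)=\Delta$, and $t_\Delta=1+O(\nu^{1/2}+\|u_0-\bar u\|_{\mathcal G_R}+\Delta)$. By (3.1) and Proposition 4.1, for $n\geq1$,
$$
|\nabla Z^nu|+|\nabla Z^nx|\le C^{n+1}n!^2\,(t_\Delta-t+1/n)^{-3n/2}.\tag{4.7}
$$

**Step 2.** *The limit.* Along a sequence $\Delta\to0$ we have $t_\Delta\to T$. By (4.7) and (2.2), all space derivatives of $(x,u)$ are bounded and Lipschitz in time, locally in $Y>0$. After a further extraction they converge locally uniformly. Since $\alpha,\beta\rightharpoonup1$, the limit solves (1.2). The Dirichlet condition is preserved because $|u|\lesssim Y$.

The limit satisfies (4.7) with $T$ in place of $t_\Delta$. It satisfies (1.3), by Fatou's lemma for the second condition. The right side of (4.7) is bounded up to $t=T$ for each $n$. Using (1.2) for time derivatives, $(x,u)$ extends smoothly to $[0,T]\times\{Y>0\}$.

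Since $\|\langle\omega\rangle_4\|\lesssim1$, the vorticity is uniformly Hölder in $Y$. Near the wall, $\partial_t(x_Y/x_X)=\omega/x_X^2$ and $x_Xu_Y=\omega+x_Yu_X$. Hence $\nabla x$ and $\nabla u$ are continuous up to the wall, and the solution is regular. Uniqueness is proved in Appendix A.

Lemma 2.2 applies to the limit. The functions $\Sigma$ are uniformly Lipschitz, so $\Sigma(T)=0$, and $\Sigma(t)\ge0.99(T-t)$ by Lemma 2.2(c). Thus $\nabla x\neq0$ for $t<T$, and $\nabla x(T)$ vanishes at a single point $z^*=(X^*,\gamma(T,X^*))$. At that point
$$
x_{YY}\ne0,\qquad S_X=S_{XX}=0,\qquad S_{XXX}>0,\qquad S_{Xt}<0 .\tag{4.8}
$$

**Step 3.** *Eulerian variables.* For $t<T$, define $y$ by Lemma 2.1. Near the wall, $y=\int_0^YdY'/x_X$ along the level curve of $x$. Farther out, it is obtained from the flow of the smooth field $D$. So $y$ and $v:=y_t$ are continuous, vanish on the wall, and are smooth in $z$ for $Y>0$. Differentiating $\{x,y\}=1$ in time gives $u_x+v_y=0$. As $D=\partial_y$, (1.2) becomes the momentum equation in (1.1).

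Finally, $\|q\|_4\lesssim1$ implies that $\int_0^T\sup_X|q|\,dt\to0$ as $Y\to\infty$. So $(x,u)$ converges to the solution $(x,\dot x)$ of $\ddot x=-P(t,x)$ with data $(X,u^E(0,X))$. Along that solution $\dot x=u^E(t,x)$, which gives the condition at infinity. ∎

## 5. Self-similar separation

We now prove (ii)–(iv). Constants may depend on the solution. By the symmetry $(X,x,u)\mapsto(-X,-x,-u)$, we may assume that $\iota:=\operatorname{sgn}x_{YY}(T,z^*)=1$. We extend $x$ smoothly past $t=T$ near $z^*$.

**Step 1.** *Normal form.* By Taylor's formula, $x=S(t,X)+B^2$ near $(T,z^*)$, with $B$ smooth and $B_Y>0$.

We use the following classical result [10, Theorem 7.5.13]. If $S(t,X)$ is smooth, with $S_X=S_{XX}=0<S_{XXX}$ at $(T,X^*)$, then locally $S=x^*(t)+\varepsilon(t)A+A^3$. Here $x^*(t)$, $\varepsilon(t)$ and $A(t,X)$ are smooth, $A_X>0$, and $A(T,X^*)=\varepsilon(T)=0$. Thus
$$
x=x^*(t)+\varepsilon A+A^3+B^2 .\tag{5.1}
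$$
By (4.8), $\varepsilon=k_0\tau+O(\tau^2)$ with $k_0>0$.

Let $j=1/\{A,B\}>0$, seen as a function of $(t,A,B)$, and let $j_0=j(T,0,0)$. Since $DB=(\varepsilon+3A^2)/j$, along level curves of $x$ we have
$$
dy=\frac{j\,dB}{\varepsilon+3A^2}.\tag{5.2}
$$
Fix a small box $|A|\le A_0$, $|B|\le B_0$, with $2B_0^2<A_0^3$. For $|x-x^*|\le B_0^2/2$, the level curve crosses it as a graph over $B\in[-B_0,B_0]$.

**Step 2.** *Outside the box.* At time $T$, follow the level curve $x=x^*(T)$ backwards from its entry point $B=-B_0$. It cannot tend to $z^*$, for it would then form a loop enclosing a second critical point. It cannot go to $Y=\infty$, where $DY>0$. So it reaches the wall in finite time. In the same way, the forward orbit from the exit point reaches $Y=Y_2$ in finite time.

Both crossings are transversal. For $(t,x)$ near $(T,x^*(T))$, the two travel times are therefore bounded, together with all their $x$-derivatives.

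**Step 3.** *The normal displacement.* We have $|j-j_0|\lesssim\tau+|A|+|B|$. Along a level curve in the box,
$$
\frac\tau{\varepsilon+3A^2}\lesssim1,\qquad\frac{|A|}{\varepsilon+3A^2}\lesssim|x-x^*-B^2|^{-1/3},\qquad\frac{|B\,dB|}{\varepsilon+3A^2}=\frac{|dA|}2 .
$$
Each of these has a bounded integral. Replacing $j$ by $j_0$ in (5.2) thus costs $O(1)$. Extending the integral to $|B|\ge B_0$ along the curve (5.1) also costs $O(1)$, since $|A|\gtrsim|B|^{2/3}$ there.

With $A=\varepsilon^{1/2}a$ and $B=\varepsilon^{3/4}b$, we obtain
$$
\Big(\frac{x-x^*}{\varepsilon^{3/2}},\ \frac{\varepsilon^{1/4}y}{j_0}\Big)=\Phi(a,b)+\big(0,O(\tau^{1/4})\big),\tag{5.3}
$$
$$
y^*=2j_0\varepsilon^{-1/4}\mathcal Y^*\big(\varepsilon^{-3/2}(x-x^*)\big)+O(1).\tag{5.4}
$$

Estimate (5.3) holds in $C^k$ on compact sets of $(a,b)$. To see this, use $(\mathcal X,b)$ as coordinates, with $\mathcal X=a+a^3+b^2$. The main error is
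$$
\frac1{j_0}\int_{-B_0\varepsilon^{-3/4}}^b\frac{j(t,\varepsilon^{1/2}\tilde a,\varepsilon^{3/4}\tilde b)-j_0}{1+3\tilde a^2}\,d\tilde b .
$$
Its $b$-derivative is $O(\tau^{1/2})$ in $C^k$. Since $\partial_{\mathcal X}\tilde a=(1+3\tilde a^2)^{-1}$, every $\mathcal X$-derivative of the integrand is bounded by
$$
C\,\frac{\varepsilon^{1/2}(1+|\tilde a|)+\varepsilon^{3/4}|\tilde b|}{1+\tilde a^2}.
$$
As $1+|\tilde a|\approx(1+|\tilde b|)^{2/3}$, the integral of this bound is $O(\tau^{1/4})$. The tail of the integral defining $\Phi$ is treated likewise, and the travel time from the wall by Step 2.

**Step 4.** *Proof of (ii) and (iii).* Differentiating (5.1) in time at fixed $z$ gives
$$
u=\dot x^*+\dot\varepsilon A+(\varepsilon+3A^2)A_t+2BB_t .\tag{5.5}
$$
Hence $u=\dot x^*-k_0^{3/2}\tau^{1/2}a+O(\tau^{3/4})$, in $C^k$ on compact sets of $(a,b)$. Since $\Phi$ is a diffeomorphism onto $\mathcal D$, we can invert (5.3) over any compact subset of $\mathcal D$. This proves (ii), with
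$$
\lambda_1=k_0^{3/2},\qquad\lambda_2=j_0k_0^{-1/4}.
$$

At $z^*$ we have $A,B=O(\tau)$, so $(a,b)\to0$. Also $\Phi(0,0)=(0,\mathcal Y^*(0))$, where $\partial_{\mathcal X}\Theta=-1$, and $\omega(T,z^*)=0$ because $\nabla x(T,z^*)=0$. This gives the first part of (iii).

At fixed $x-x^*$ and $B$, one has $|\partial_\varepsilon(\varepsilon+3A^2)|\le1$. Replacing $\varepsilon$ by $k_0\tau$ in (5.4) thus produces a relative error $O(\tau)$. This completes (iii).

**Step 5.** *Proof of (iv).* The value $u(t,x,y)$ is read on the orbit of $D$ issued from the wall, at time $y$. The value $u(t,x,y^*+y)$ is read on the orbit issued from $\{Y=Y_2\}$. On bounded intervals of $y$, these orbits depend continuously on $(t,x)$ up to $t=T$. This defines $f_\mp$.

By Step 2, the limit orbits approach $z^*$ along the two branches of the cusp $A=-|B|^{2/3}$. There (5.2) gives $|y|\sim j_0|B|^{-1/3}$, and (5.5) gives $u-\dot x^*(T)\sim k_0|B|^{2/3}$. As $k_0j_0^2=\lambda_1\lambda_2^2$, Theorem 1 is proved. ∎

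## Appendix A. Uniqueness

Let $(x_1,u_1)$ and $(x_2,u_2)$ be regular solutions with the same data. Hats denote differences, $D=\{x_1,\cdot\}$, norms are taken in $L^2(e^{-Y}dz)$, and constants may depend on $\nu$ and on the solutions. We have
$$
\hat\omega_t=\nu D\hat q+\nu\{\hat x,q_2\},\qquad\hat q=D\hat\omega+\{\hat x,\omega_2\},
$$
$$
\hat u_t=\nu\hat q+O(|\hat x|),\qquad D\hat u=\hat\omega-\{\hat x,u_2\},
$$
and $\hat q=0$ on the wall. By (1.3), $\partial_Xx_1\ge1/2$ near the wall, so (3.11) and (3.16) are available. Testing the first equation with $\hat\omega$, we get, for some $\Lambda\ge1$ in $L^2_t$,
$$
\frac d{dt}\|\hat\omega\|^2+\nu\|\hat q\|^2\lesssim\Lambda^2\big(\|\hat\omega\|^2+\|\nabla\hat x\|^2\big).
$$

For every $H\ge1$, the Gevrey bound in (1.3) gives
$$
\|Z\hat u\|\lesssim H^2\|\hat u\|+e^{-cH}.
$$
Indeed, $Z$ is the gradient in the variables $(X,M^{-1}\log(e^Y-1))$. Localise to unit cells with Gevrey cutoffs, and split frequencies at $H^2$. One can then sum over the cells, because the measure is finite and its density is comparable to a constant on each cell.

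By (3.11), it follows that
$$
\|\nabla\hat x_t\|=\|\nabla\hat u\|\lesssim\|\hat\omega\|+\|\nabla\hat x\|+H^2\|\hat u\|+e^{-cH}.
$$
The quantity $E=\|\hat\omega\|^2+H\|\hat u\|^2+\|\hat x\|^2+H^{-1}\|\nabla\hat x\|^2$ therefore satisfies $E'\lesssim\Lambda^2HE+e^{-2cH}$, with $E(0)=0$. Hence
$$
\|\hat x(t)\|^2\lesssim\exp\Big(CH\int_0^t\Lambda^2-2cH\Big).
$$
Letting $H\to\infty$ shows that $\hat x=0$ as long as $C\int_0^t\Lambda^2<2c$. Finitely many repetitions cover any compact time interval. ∎

## Appendix B. Nondegenerate data are open and dense in $\mathcal S$

Openness follows from the implicit function theorem and compactness.

For density, let $u\in\mathcal S$. Choose a compact strip $\mathcal K=\mathbb T\times[y_1,y_2]$, with $y_1>0$, outside whose interior $u_x$ exceeds $-1/\bar T$ by a fixed amount. Let $\chi(y)$ be a Gevrey-$3/2$ cutoff, compactly supported in $(0,\infty)$ and equal to $1$ on $[y_1,y_2]$. We make four perturbations, each much smaller than the previous one.

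1. At a minimiser $(x_0,y_0)$, add a multiple of $(y-y_0)^2\chi$ to ensure $u_{yy}\ne0$ there. This part of $\{u_y=0\}$ then survives later perturbations. So the datum stays in $\mathcal S$, with all its minimisers inside $\mathcal K$.

2. By Sard's theorem, adding a multiple of $y\chi$ makes $0$ a regular value of $u_y$ in $\mathcal K$. At any minimiser, the Lagrange condition $u_{xx}u_{yy}=u_{xy}^2$ then forces $u_{yy}\ne0$.

3. Pick a minimiser $(x_0,y_0)$ of the new datum, and subtract a positive multiple of $\sin(x-x_0)\chi$. The set $\{u_y=0\}\cap\mathcal K$ is unchanged. The remaining minimisers lie on $x=x_0$ and are nondegenerate, so there are finitely many.

4. Subtract a positive multiple of $\sin(x-x_0)\chi_1(y)$, where the cutoff $\chi_1$ equals $1$ near $y_0$ and $0$ near the other minimisers. This leaves a unique minimiser, which is nondegenerate. ∎
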